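# Finite generation of cohomology in the Verlinde category

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Etingof–Ostrik finite generation conjecture for all Frobenius exact finite symmetric tensor categories. Equivalently, we extend the Friedlander–Suslin theorem to finite group schemes in the Verlinde category $\mathrm{Ver}_p$. More generally, an affine group scheme of finite type in $\mathrm{Ver}_p$ has the cohomological finite generation property if and only if its underlying ordinary group scheme is geometrically reductive. This includes Venkatesh's groups $GL(X)$ and the supergroups $GL(m|n)$.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. Etingof and Ostrik conjectured that, in every finite tensor category, $\mathrm{Ext}^*(\mathbf 1,\mathbf 1)$ is a finitely generated algebra and each $\mathrm{Ext}^*(\mathbf 1,M)$ is a finitely generated module over it [EO1, Conjecture 2.18]. See [Be] for a recent account.

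### Previous results

For symmetric categories in characteristic $p$, the general results known are the following.

* Friedlander and Suslin [FS] proved the conjecture for finite group schemes, that is, for categories with a symmetric fibre functor to $\mathrm{Vec}$.
* Drupieski [Dr] proved it for finite supergroup schemes, that is, for categories with a symmetric fibre functor to $\mathrm{sVec}$.
* Touzé and van der Kallen [TvdK] extended the Friedlander–Suslin theorem to all ordinary geometrically reductive group schemes, with coefficients in any finitely generated commutative algebra.

In characteristic $p$ the natural replacement for $\mathrm{sVec}$ is $\mathrm{Ver}_p$, the semisimplification of $\mathrm{Rep}_k(\mathbb Z/p)$. A finite symmetric tensor category admits a symmetric tensor functor to $\mathrm{Ver}_p$ if and only if it is *Frobenius exact* [EO2, CEO]. Since $\mathrm{Ver}_2=\mathrm{Vec}$ and $\mathrm{Ver}_3=\mathrm{sVec}$, the results above cover this class for $p\le 3$.

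For $p\ge5$ the conjecture for this class has, to my knowledge, been open. The closest results are Etingof's computation of Koszul complexes in $\mathrm{Ver}_p$ [Et], and the computation by Etingof and Hu [EH] of Chevalley–Eilenberg and de Rham cohomology in the linearly reductive case, where higher Ext groups vanish.

### New results

**Theorem A.** *Let $\mathcal C$ be a Frobenius exact finite symmetric tensor category over $k$. Then $\mathrm{Ext}^*_{\mathcal C}(\mathbf 1,\mathbf 1)$ is a finitely generated $k$-algebra, and $\mathrm{Ext}^*_{\mathcal C}(M,M')$ is a finitely generated module over it for all $M,M'\in\mathcal C$.*

For an affine group scheme $G$ in $\mathrm{Ver}_p$, let $G_0$ be its underlying ordinary group scheme. A *$G$-module* is an $\mathcal O(G)$-comodule in the ind-completion of $\mathrm{Ver}_p$. Put $H^*(G,M)=\mathrm{Ext}^*_G(\mathbf 1,M)$.

**Theorem B.** *For an affine group scheme $G$ of finite type in $\mathrm{Ver}_p$, the following are equivalent.*

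1. *The connected algebraic group $(G_0)^\circ_{\mathrm{red}}$ is reductive (possibly trivial).*
2. *For every finitely generated commutative $G$-algebra $A$, the $k$-algebra $H^*(G,A)$ is finitely generated. Moreover, $H^*(G,M)$ is a finitely generated $H^*(G,A)$-module for every finitely generated $G$-equivariant $A$-module $M$.*

Since $\mathrm{sVec}\subset\mathrm{Ver}_p$ for odd $p$, Theorem B applies to every supergroup with reductive even part. As far as I know, it is new already for $GL(m|n)$.

Theorem A does not cover categories that are not symmetric, or symmetric ones that are not Frobenius exact. The latter are now known to fibre over the higher Verlinde categories $\mathrm{Ver}_{p^n}$ [CF, OA]. Our proof uses the semisimplicity of $\mathrm{Ver}_p$.

### Method

We start from an idea of Venkatesh [V]. Because the nontrivial simple objects of $\mathrm{Ver}_p$ have finite symmetric algebras, $GL(X)$ is a finite thickening of an ordinary reductive group $\Gamma=\prod GL_{n_i}$. He uses this to reduce finiteness of highest weight modules to the ordinary theory. We make the corresponding reduction for cohomology.

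The obstacle is the Hochschild–Serre spectral sequence of the Frobenius kernel $\mathbf N\subset GL(X)$, in which we need enough permanent cycles. In [FS, Dr, TvdK] such "universal classes" come from strict polynomial functors and their variants. We construct them in three steps.

1. Map the cobar complex of a truncated de Rham algebra of $\mathbf N$ to the cochain complex of $\mathbf N$.
2. Give the simple object $L_i$ weight $i+1$. The fusion rules make the resulting filtration compatible with the group law. Cohomology of the de Rham cobar complex in degree $n$ has weight exactly $pn$, which forces $\Gamma$-equivariant formality.
3. Descend along the Frobenius map of $\Gamma$ using the Steinberg module.

The use of de Rham complexes together with step 3 follows the strategy of Petrov's work [P] on ordinary classifying stacks. The weights in step 2 are modelled on the Kazhdan grading of a Slodowy slice. The calculation for a single $L_i$ is a version of [Et, Proposition 5.1].

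## 2. Preliminaries

We use the following theorem. The criterion for geometric reductivity in it is due to Waterhouse.

**Theorem 2.1** ([TvdK, §1, Theorems 1.1, 1.2 and 1.5]). *Let $Q$ be an ordinary affine group scheme of finite type over $k$. If $Q^\circ_{\mathrm{red}}$ is reductive, then statement 2 of Theorem B holds for $Q$ and ordinary algebras and modules. Conversely, if $A^Q$ is finitely generated for all finitely generated commutative $Q$-algebras $A$, then $Q^\circ_{\mathrm{red}}$ is reductive.*

This gives both main theorems for $p=2$. **From now on $p$ is odd.**

### 2.1. The Verlinde category

Let $\mathcal V$ be the ind-completion of $\mathrm{Ver}_p$. It is semisimple, with self-dual simple objects $L_1=\mathbf 1,L_2,\dots,L_{p-1}=\Pi$. Here $\Pi$ is the odd line, and $\Pi\otimes L_i\cong L_{p-i}$. The fusion rules (see [V, §2]) give
$$L_l\subset L_i\otimes L_j\quad\Longrightarrow\quad l\le i+j-1. \tag{1}$$

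Semisimplification commutes with exterior powers of degree less than $p$, and $\mathrm{Sym}^a(\Pi\otimes Y)\cong\Pi^{\otimes a}\otimes\Lambda^aY$. Hence
$$
\begin{aligned}
\Lambda^iL_i&\cong\mathbf 1, & \Lambda^bL_i&=0\quad(b>i,\ i\le p-2),\\
\mathrm{Sym}^{p-i}L_i&\cong\Pi^{\otimes(i+1)},\qquad & \mathrm{Sym}^aL_i&=0\quad(a>p-i,\ i\ge2).
\end{aligned}\tag{2}
$$

We identify vector spaces with sums of copies of $\mathbf 1$ and call these objects *ordinary*. Put $Y^\natural=\mathrm{Hom}(\mathbf 1,Y)$, the ordinary part of $Y$. This functor is exact and preserves algebra and module structures.

An object is *finite* if it has finite length. A module over an algebra $B$ is *finite over $B$* if it is a quotient of $B\otimes Z$ for a finite object $Z$. When $B$ is ordinary, this means that all its multiplicity spaces are finitely generated $B$-modules.

### 2.2. Taking $p$-th powers

Graded objects and complexes carry the Koszul sign rule. For a subobject $Z$ of a commutative algebra, $Z^p$ denotes the image of $\mathrm{Sym}^pZ$.

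**Lemma 2.2.** *Let $A$ be a graded-commutative algebra in $\mathcal V$. Let $J$ be an ideal generated by simple homogeneous subobjects $Z_\alpha$ with $Z_\alpha^p=0$. Then $Z^p=0$ for every simple homogeneous $Z\subset J$.*

*Proof.* By (2), $\mathrm{Sym}^pZ=0$ unless $Z$ is $\mathbf 1$ in even degree or $\Pi$ in odd degree. In those two cases $Z$ is invertible and the symmetry on $Z\otimes Z$ is the identity. Thus $\bigoplus_n\mathrm{Hom}(Z^{\otimes n},A)$ is an ordinary commutative ring. By semisimplicity, the inclusion of $Z$ is a finite sum of maps $f_\alpha:Z\to Z_\alpha A$. Its $p$-th power in this ring is $\sum f_\alpha^p=0$. ∎

For a commutative algebra $A$ in $\mathcal V$, let $I_A$ be the ideal generated by all simple subobjects not isomorphic to $\mathbf 1$. Then $\overline A=A/I_A$ is the largest ordinary quotient of $A$, and $\overline{A\otimes A'}=\overline A\otimes\overline{A'}$. By definition, $\mathcal O(G_0)=\overline{\mathcal O(G)}$.

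By (2) and Lemma 2.2, the $p$-th power map on $A^\natural$ kills $I_A^\natural$. It therefore gives a natural $k$-algebra map $\overline A^{(1)}\to A$ from the Frobenius twist, with nil kernel and with image
$$A^{[p]}=\{a^p:a\in A^\natural\}.$$
In particular,
$$(A\otimes A')^{[p]}=A^{[p]}\otimes A'^{[p]}.\tag{3}$$

If $A$ is finitely generated, then $A^{[p]}$ is a finitely generated ordinary algebra and $A$ is finite over it. Indeed, $A$ is a quotient of $\mathrm{Sym}(Y^\natural)\otimes\mathrm{Sym}(Y')$ for a finite object $Y=Y^\natural\oplus Y'$, and $\mathrm{Sym}(Y')$ is finite by (2).

### 2.3. Cobar complexes

Let $D$ be a commutative bialgebra in the category of nonnegatively graded complexes in $\mathcal V$, and let $M$ be a right $D$-comodule in that category. Write
$$C(D,M)=\mathrm{Tot}\,(M\otimes D^{\otimes\bullet}),\qquad C(D)=C(D,\mathbf 1)$$
for the cobar complexes. Concatenation makes $C(D)$ a dg algebra and $C(D,M)$ a right dg module over it. The functor $C(D,-)$ is exact and preserves quasi-isomorphisms.

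The product on $C(D)$ is the Alexander–Whitney product of the cosimplicial commutative dg algebra $D^{\otimes\bullet}$. By the Eilenberg–Zilber theorem, $H^*(C(D))$ is graded-commutative, and there is a natural Künneth isomorphism of algebras
$$H^*(C(D))\otimes H^*(C(D'))\cong H^*(C(D\otimes D')).$$
The maps and homotopies in that theorem are integral combinations of cosimplicial operators, so it applies in $\mathcal V$.

For a group scheme $G$ put $C(G,M)=C(\mathcal O(G),M)$. Since $\mathcal V$ is semisimple, the injective $G$-modules are the summands of the modules $Y\otimes\mathcal O(G)$ with $Y$ trivial. The usual tensor identity $M\otimes\mathcal O(G)\cong M_{\mathrm{triv}}\otimes\mathcal O(G)$ shows that the tensor product of an injective with any module is injective.

As in the ordinary case, $C(G,M)$ computes the derived functors $\mathcal H^*(G,M)\in\mathcal V$ of the invariants $M\mapsto M^G$. Its multiplicity spaces are
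$$\mathrm{Hom}(L_i,\mathcal H^*(G,M))=H^*(G,L_i\otimes M).$$
Thus statement 2 of Theorem B also implies that the whole object $\mathcal H^*(G,M)$ is finite over $H^*(G,A)$. For supergroups this accounts for both parities.

## 3. The Frobenius quotient

Let $G$ be an affine group scheme of finite type in $\mathrm{Ver}_p$. By (3), $\mathcal O(G)^{[p]}$ is an ordinary Hopf subalgebra. Define
$$Q=\mathrm{Spec}\,\mathcal O(G)^{[p]},\qquad N=\ker(G\to Q).$$
These constructions are functorial in $G$. By §2.2, $N$ is finite, and $Q$ is a closed subgroup scheme of $G_0^{(1)}$ with the same reduced subgroup. The composite $G_0\to Q\to G_0^{(1)}$ is the usual Frobenius map.

**Lemma 3.1.** *We have $\mathcal O(G)^N=\mathcal O(Q)$ and $\mathcal H^n(N,\mathcal O(G))=0$ for $n>0$.*

*Proof.* Write $H=\mathcal O(G)$ and $K=\mathcal O(Q)$. The map $(g,x)\mapsto(g,gx)$ is an isomorphism $G\times N\to G\times_QG$. Hence
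$$H\otimes_KH\cong H\otimes\mathcal O(N),\tag{4}$$
compatibly with the action of $H$ on the first factors and of $N$ on the second factors.

We first show that $H$ is faithfully flat over $K$. Let $\mathfrak m\subset K$ be a maximal ideal. Since $H$ is finite over $K$, we can choose a finite subobject $Z\subset H_{\mathfrak m}$ mapping isomorphically onto $H/\mathfrak mH$. The map $f:K_{\mathfrak m}\otimes Z\to H_{\mathfrak m}$ is an isomorphism modulo $\mathfrak m$. It is surjective by Nakayama's lemma, applied to multiplicity spaces.

By (4), its base change to $H_{\mathfrak m}$ is a surjection
$$f':H_{\mathfrak m}\otimes Z\longrightarrow H_{\mathfrak m}\otimes\mathcal O(N).$$
The target is a projective $H_{\mathfrak m}$-module, so $f'$ splits. Thus $\ker f'$ is finite over $K_{\mathfrak m}$ and vanishes modulo $\mathfrak m$, and so it is zero. Since $K_{\mathfrak m}\otimes Z\subset H_{\mathfrak m}\otimes Z$, the map $f$ is injective too. Therefore $H_{\mathfrak m}\cong K_{\mathfrak m}\otimes Z$, and $Z\ne0$ because $K_{\mathfrak m}\subset H_{\mathfrak m}$. This proves faithful flatness.

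Now $K\to C(N,H)$ is a map of complexes of $K$-modules. By (4), applying $H\otimes_K-$ turns it into the quasi-isomorphism $H\to H\otimes C(N,\mathcal O(N))$. Hence it is itself a quasi-isomorphism. ∎

Let $E_G^n=\mathcal O(G)^{\otimes(n+1)}$, with the diagonal right regular action. Its differential is the alternating sum of insertions of the unit, and its product is the Alexander–Whitney product. Then $E_G$ is a dg $G$-algebra and an injective resolution of $\mathbf 1$. For a $G$-module $M$ define
$$\mathcal R_G(M)=\big((M\otimes E_G)^N\big)^\natural.$$

Each $M\otimes E_G^n$ is isomorphic to $Y\otimes\mathcal O(G)$ with $Y$ trivial. By Lemma 3.1, it is $N$-acyclic, and the corresponding term of $\mathcal R_G(M)$ is $Y^\natural\otimes\mathcal O(Q)$. So $\mathcal R_G(M)$ is a complex of ordinary injective $Q$-modules, and
$$H^*(\mathcal R_G(M))=H^*(N,M),\qquad H^*(\mathcal R_G(M)^Q)=H^*(G,M).$$
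The first identification is given by the quasi-isomorphisms
$$(M\otimes E_G)^N\longrightarrow C(N,M\otimes E_G)\longleftarrow C(N,M).\tag{5}$$
They respect cup products. They are also $G$-equivariant, where $G$ acts on the factors $\mathcal O(N)$ by conjugation.

If $A$ is a $G$-algebra and $M$ is an equivariant right $A$-module, then $\mathcal R_G(A)$ is an ordinary dg $Q$-algebra and $\mathcal R_G(M)$ is a dg module over it. The ordinary double complex $C(Q,\mathcal R_G(M))$ gives a first-quadrant spectral sequence
$$E_2^{s,t}(M)=H^s(Q,H^t(N,M))\Longrightarrow H^{s+t}(G,M).\tag{6}$$
It is a spectral sequence of modules over the spectral sequence of algebras $E_r(A)$. On $E_2$ the products are cup products, up to the usual signs.

## 4. Truncated de Rham complexes

For a finite nonnegatively graded complex $Y$ in $\mathcal V$, put
$$T(Y)=\mathrm{Sym}(Y)\big/\big(Z^p:\ Z\subset Y\text{ a simple homogeneous subobject}\big).$$
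Here $Z$ need not be a subcomplex. Every graded derivation $\partial$ of $\mathrm{Sym}(Y)$ descends to $T(Y)$. Indeed, if $\mathrm{Sym}^pZ\neq0$, then $Z$ is invertible with trivial symmetry, and the Leibniz rule gives $\partial(z^p)=p\,\partial(z)z^{p-1}=0$. In particular $T(Y)$ is a commutative dg algebra.

By Lemma 2.2, it suffices to impose the relations for the summands in one decomposition of $Y$ into simple graded objects. Hence $T(Y)$ is finite and $T(Y\oplus Y')=T(Y)\otimes T(Y')$. The same lemma shows that $Z^p=0$ for every simple homogeneous subobject of the augmentation ideal $T(Y)^+$. Therefore every chain map $Y\to T(Y')^+$ extends uniquely to a dg algebra map $T(Y)\to T(Y')$.

For a finite object $U$, define
$$\Omega(U)=T\big(U\xrightarrow{\ \sim\ }dU\big),$$
with $U$ in degree $0$ and a copy $dU$ in degree $1$. Its degree zero part is $T(U)$. We have $\Omega(U\oplus U')=\Omega(U)\otimes\Omega(U')$, and the following extension property holds.

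> **(E)** Every morphism $U\to T(U')^+$ extends uniquely to a dg algebra map $\Omega(U)\to\Omega(U')$.

We regard $T(U)$ and $\Omega(U)$ as bialgebras by making $U$ primitive. The projection $\Omega(U)\to T(U)$ is a map of dg bialgebras.

Define the **weight** grading on $\Omega(U)$ by giving the $L_i$-isotypic components of $U$ and $dU$ weight $i+1$ and extending multiplicatively. The differential and the coproduct preserve weight, so the cobar complexes are graded by weight too.

**Proposition 4.1.** *Put $P=H^*(C(\Omega(U)))^\natural$.*

1. *$P$ is a finitely generated commutative algebra concentrated in even degrees. Its degree $n$ part has weight exactly $pn$.*
2. *$H^*(C(T(U)))$ is finite over $P$.*

*Proof.* First let $U=L_i$. Write $\Omega=\Omega(U)$, $T=T(U)$, $\mathcal P=H^*(C(\Omega))$ and $\mathcal H=H^*(C(T))$. By (2) and the truncation relations, for every $1\le i\le p-1$ we have
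$$\Omega=\bigoplus_{0\le a\le p-i,\ \ 0\le b\le i}\mathrm{Sym}^aL_i\otimes\Lambda^bL_i.$$
The $(a,b)$ summand has cohomological degree $b$. Call $a+b$ its polynomial degree.

Let $\iota$ be the derivation of degree $-1$ that is zero on $U$ and inverse to $d$ on $dU$. Then $d\iota+\iota d$ is multiplication by the polynomial degree. So the parts of polynomial degree $1,\dots,p-1$ are acyclic. The part of polynomial degree $p$ is the single object
$$\omega=\mathrm{Sym}^{p-i}L_i\otimes\Lambda^iL_i\cong\Pi^{\otimes(i+1)},$$
in cohomological degree $i$. Thus the projection
$$q:\Omega/\mathbf 1\longrightarrow\omega$$
is a quasi-isomorphism. Since the coproduct preserves polynomial degree, $q$ is a map of dg $\Omega$-comodules, with $\omega$ a trivial comodule.

The normalized cobar complex of $\Omega$ is the tensor algebra on $\Omega^+[-1]$. Filter it by tensor length; this filtration is finite in each polynomial degree. The cohomology of the associated graded algebra is the tensor algebra on $w=\omega[-1]$. It has at most one term in each polynomial degree, so there are no further differentials and no extension problems. Hence, as an algebra,
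$$\mathcal P=\bigoplus_{n\ge0}w^{\otimes n},\qquad w\cong\Pi^{\otimes(i+1)},\quad \deg w=i+1,\quad \mathrm{wt}\,w=p(i+1).\tag{7}$$

Next consider the exact sequence of dg $\Omega$-comodules
$$0\to\mathbf 1\to\Omega\to\Omega/\mathbf 1\to0.$$
Regard it as a sequence of dg $T$-comodules and apply $C(T,-)$. Using $q$, we get an exact sequence of right $\mathcal H$-modules
$$\omega\otimes\mathcal H\xrightarrow{\ \partial\ }\mathcal H\longrightarrow H^*(C(T,\Omega)).$$
The $T$-comodule $\Omega^b$ is $\Lambda^bL_i\otimes T$ with trivial first factor, so it is injective. Therefore $H^*(C(T,\Omega))$ is the cohomology of the finite complex of invariants of $\Omega$, and has finite length.

Connecting maps are natural for $C(\Omega,-)\to C(T,-)$. Hence the restriction of $\partial$ to $\omega\otimes\mathbf 1$ factors through $\mathcal P^{i+1}=w$. So the image of $\partial$ lies in $w\mathcal H$, and $\mathcal H/w\mathcal H$ has finite length. Since $w$ has positive degree, induction on degree shows that $\mathcal H$ is finite over $\mathcal P$.

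For general $U=\bigoplus_jL_{i_j}$, use the Künneth isomorphism. The algebra $H^*(C(\Omega(U)))$ is a tensor product of algebras (7), with generators $w_j$, and $H^*(C(T(U)))$ is finite over it. Its degree $n$ part has weight $pn$ and is a sum of copies of $\Pi^{\otimes n}$. Thus $P$ is precisely its even-degree part.

Finally, the objects $w_j^{\otimes2}\cong\mathbf 1$ generate an ordinary polynomial subalgebra of $P$. Both $P$ and $H^*(C(T(U)))$ are finite over this subalgebra, which proves the remaining assertions. ∎

## 5. Universal classes for $GL(X)$

Let $X=\bigoplus_i n_iL_i$ be finite. Let $\mathbf G=GL(X)$, so that $\mathbf G(A)=\mathrm{Aut}_A(A\otimes X)$. Put $U=(X\otimes X^*)^*$, and let $\delta:U\to U\otimes U$ be dual to composition of endomorphisms.

Venkatesh [V, §3] shows that
$$\Gamma:=\mathbf G_0=\prod_iGL_{n_i},$$
and that the inclusion $\mathbf G\to\mathfrak{gl}(X)$ identifies $\mathbf G$, as a scheme, with $\Gamma\times\mathfrak{gl}(X)_{\neq0}$. Here $\mathfrak{gl}(X)_{\ne0}$ is the sum of the nontrivial isotypic components. In other words,
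$$\mathcal O(\mathbf G)=\mathrm{Sym}(U)[{\det}^{-1}],$$
where $\det\in\mathrm{Sym}(U^\natural)$ is the product of the determinants of the ordinary blocks. This expresses the fact that an endomorphism of $A\otimes X$ is invertible exactly when it is invertible modulo the locally nilpotent ideal $I_A$.

Let $\mathbf N$ and $\mathbf Q$ be the groups of §3 for $\mathbf G$. Since $\Gamma$ is reduced, $\mathbf Q=\Gamma^{(1)}=\Gamma/\Gamma_1$, where $\Gamma_1$ is the ordinary Frobenius kernel. Write $F^*$ for inflation from $\mathbf Q$ to $\Gamma$.

### 5.1. The weight filtration

Use the coordinate $x=g-1$ on $\mathbf G$. Then $\mathbf N$ is defined by the equations $u^p=0$ for $u\in U^\natural$, so $\mathcal O(\mathbf N)=T(U)$ as an algebra. The identity $(1+x)(1+y)=1+x+y+xy$ gives its coproduct:
$$\Delta|_U=\mathrm{id}\otimes1+1\otimes\mathrm{id}+\delta.\tag{8}$$

By (E), this extends to a dg algebra map $\Omega(U)\to\Omega(U)\otimes\Omega(U)$. The uniqueness in (E) gives coassociativity and the counit axioms. Denote the resulting dg bialgebra by $\Omega_{\mathbf N}$.

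The group $\Gamma$ acts on $U$ by conjugation, preserving $\delta$ and the isotypic components. It therefore acts on $\Omega_{\mathbf N}$ by weight-preserving dg bialgebra automorphisms. The projection $\Omega_{\mathbf N}\to\mathcal O(\mathbf N)$ gives a map of ordinary dg $\Gamma$-algebras
$$\mathcal K:=C(\Omega_{\mathbf N})^\natural\longrightarrow C(\mathbf N,\mathbf 1)^\natural.\tag{9}$$
Put $S=H^*(\mathcal K)$.

By (1), $\delta$ sends a copy of $L_l$ in $U$ into products $L_i\otimes L_j$ with
$$(i+1)+(j+1)\ge(l+1)+2.$$
So **$\delta$ strictly raises weight**. Since $d$ preserves weight, the coproduct of $\Omega_{\mathbf N}$ equals that of $\Omega(U)$ plus terms of strictly higher weight.

Let $\mathrm{Fil}^m$ denote the sum of the components of weight at least $m$. We have shown that $\mathrm{Fil}^\bullet\mathcal K$ is a multiplicative filtration by $\Gamma$-stable subcomplexes, with
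$$\mathrm{gr}\,\mathcal K=C(\Omega(U))^\natural.$$
It is finite in each cohomological degree, because each $\mathcal K^n$ is finite-dimensional.

**Proposition 5.1.** *The spectral sequence of this filtration degenerates at $E_1$, and $S\cong P$ as graded algebras. Give $S$ the zero differential. Then there is an isomorphism $S\to\mathcal K$ in the derived category $D^+(\Gamma)$ of ordinary $\Gamma$-modules inducing the identity on cohomology.*

*Proof.* By Proposition 4.1,
$$H^n(\mathrm{gr}^m\mathcal K)=0\quad\text{unless $n$ is even and $m=pn$.}\tag{10}$$
The spectral sequence degenerates by parity. The induced filtration on $S^n$ has only one possibly nonzero graded piece, in weight $pn$. Hence $S\cong\mathrm{gr}\,S\cong P$.

Fix an even $n$. By (10), $\mathrm{Fil}^{pn}\mathcal K$ has no cohomology in degrees below $n$, and $\mathcal K/\mathrm{Fil}^{pn}\mathcal K$ has none in degrees above $n-2$. Hence $H^n(\mathrm{Fil}^{pn}\mathcal K)\to S^n$ is an isomorphism. We obtain $\Gamma$-equivariant chain maps
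$$S^n[-n]\xleftarrow{\ \sim\ }\tau_{\le n}\mathrm{Fil}^{pn}\mathcal K\longrightarrow\mathcal K,$$
where $\tau_{\le n}$ is canonical truncation and the left arrow is a quasi-isomorphism. Their sum over all even $n$ is the required isomorphism. ∎

### 5.2. Finiteness over $S$

By (9) and restriction, $S$ acts on the cohomology of every closed subgroup of $\mathbf N$.

**Proposition 5.2.** *Let $N\subset\mathbf N$ be a closed subgroup scheme and $B$ a finitely generated ordinary commutative algebra. Let $M\in\mathcal V$ be finite over $B$, with a $B$-linear action of $N$. Then $H^*(N,M)$ is finite over $B\otimes S$.*

*Proof.* Suppose first that $N=\mathbf N$. Filter $C(\mathbf N,M)^\natural$ by weight, placing $M$ in weight zero. This filtration is finite in each degree. By the counit axiom, the coaction on $M$ is $\mathrm{id}\otimes1$ plus terms of positive weight. Thus we have a filtered dg module over $B\otimes\mathcal K$, whose spectral sequence has
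$$E_1=\big(M\otimes H^*(C(T(U)))\big)^\natural.$$

By Proposition 4.1, $E_1$ is finite over the noetherian ring $B\otimes P$. By Proposition 5.1, this ring consists of permanent cycles in the spectral sequence of $B\otimes\mathcal K$. So $E_\infty$ is a subquotient of $E_1$ as a $B\otimes P$-module, and is finite. Lifts of homogeneous generators of $E_\infty$ generate $H^*(\mathbf N,M)$ over $B\otimes S$.

For general $N$ we use two facts about finite tensor categories [EO1, Proposition 2.3 and Theorem 2.5]. Projective and injective objects coincide. Also, a tensor functor preserves projectives if every object of its target is a subquotient of an object in its image.

These facts apply to restriction from finite $\mathbf N$-modules to finite $N$-modules. Indeed, every finite $N$-module embeds in some $Y\otimes\mathcal O(N)$ with $Y$ finite and trivial, and this is a quotient of $Y\otimes\mathcal O(\mathbf N)$. Hence $\mathcal O(\mathbf N)$ is an injective $N$-module. The induction functor
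$$M\longmapsto M'=(M\otimes\mathcal O(\mathbf N))^N$$
is therefore exact. Being right adjoint to restriction, it also preserves injectives. Consequently restriction, followed by the counit $M'\to M$, is an isomorphism
$$H^*(\mathbf N,M')\cong H^*(N,M).$$
This isomorphism is $B\otimes S$-linear. The module $M'$ is finite over $B$, since it is a submodule of $M\otimes\mathcal O(\mathbf N)$. The first case now applies. ∎

### 5.3. Descent along Frobenius

**Theorem 5.3.** *There exist a finitely generated ordinary commutative $\mathbf Q$-algebra $R$, graded in nonnegative even degrees and given the zero differential, and a morphism*
$$\phi:R\longrightarrow\mathcal R_{\mathbf G}(\mathbf 1)\qquad\text{in }D^+(\mathbf Q)$$
*with the following properties.*

1. *The induced map $R\to H^*(\mathbf N,\mathbf 1)$ is an algebra homomorphism.*
2. *For all $N,B,M$ as in Proposition 5.2, $H^*(N,M)$ is finite over $B\otimes R$.*

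*Proof.* Put $R=S^{\Gamma_1}$. It contains all $p$-th powers in the finitely generated commutative algebra $S$. Hence $R$ is finitely generated and $S$ is finite over it.

Let $h:R\to H^*(\mathbf N,\mathbf 1)$ be the algebra map induced by (9). It is $\Gamma$-equivariant, hence $\mathbf Q$-equivariant. It has property 2 by Proposition 5.2. It remains to realize $h$ by a morphism in $D^+(\mathbf Q)$.

Proposition 5.1, the map (9), and the quasi-isomorphisms (5) give a morphism in $D^+(\Gamma)$,
$$\psi:\ F^*R\longrightarrow S\cong\mathcal K\longrightarrow C(\mathbf N,\mathbf 1)^\natural\cong F^*\mathcal R_{\mathbf G}(\mathbf 1),$$
which induces $F^*h$ on cohomology.

Let $\mathrm{St}$ be the Steinberg module of $\Gamma$. On a factor $GL_n$ we take the simple module of highest weight $(p-1)(n-1,\dots,1,0)$. The restriction of $\mathrm{St}$ to $\Gamma_1$ is simple and projective [J, II.3.18 and II.10.2]. Consider the functor
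$$\Psi(V)=\mathrm{Hom}_{\Gamma_1}(\mathrm{St},\mathrm{St}\otimes V)$$
from $\Gamma$-modules to $\mathbf Q$-modules; this is Frobenius contraction in the form given in [GK]. It is exact by projectivity. By simplicity, there is a natural isomorphism
$$\Psi(F^*V)=\mathrm{End}_{\Gamma_1}(\mathrm{St})\otimes V\cong V.$$
Thus $\Psi$ passes to derived categories, and $\phi=\Psi(\psi)$ is a morphism $R\to\mathcal R_{\mathbf G}(\mathbf 1)$. On cohomology it induces $\Psi(F^*h)=h$. ∎

We will need multiplicativity of $\phi$ only on cohomology.

## 6. Proofs of the main theorems

### Proof of Theorem B

Let $N$ and $Q$ be the groups of §3 for $G$. Since $Q_{\mathrm{red}}=(G_0^{(1)})_{\mathrm{red}}$, condition 1 is equivalent to reductivity of $Q^\circ_{\mathrm{red}}$.

**2 implies 1.** Inflate a finitely generated ordinary commutative $Q$-algebra $A$ to $G$. Then $A^Q=H^0(G,A)$ is a quotient of $H^*(G,A)$, so it is finitely generated. Apply the converse in Theorem 2.1.

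**1 implies 2.** Choose a finite subcomodule $X\subset\mathcal O(G)$ that generates the algebra $\mathcal O(G)$. Its matrix coefficients contain $X$, as one sees by applying the counit. Hence $G\to\mathbf G=GL(X)$ is a closed embedding. It induces a closed embedding $N\to\mathbf N$ and a homomorphism $Q\to\mathbf Q$.

Let $A$ and $M$ be as in statement 2, and put $B=A^{[p]}$. By (3), the coaction maps $B$ into $B\otimes\mathcal O(Q)$. So $B$ is a finitely generated ordinary $Q$-algebra. By §2.2, $M$ is finite over $B$, and $N$ acts $B$-linearly on it.

Take $R$ and $\phi$ from Theorem 5.3, and put $R'=B\otimes R$. Restriction of functions $E_{\mathbf G}\to E_G$ and the inclusion $B\subset A$ give a morphism in $D^+(Q)$,
$$\phi':\ R'\xrightarrow{1\otimes\phi}B\otimes\mathcal R_{\mathbf G}(\mathbf 1)\longrightarrow B\otimes\mathcal R_G(\mathbf 1)\longrightarrow\mathcal R_G(A).$$
On cohomology it induces a homomorphism of $Q$-algebras $R'\to H^*(N,A)$. By Theorem 5.3, this makes $H^*(N,M)$ a finitely generated equivariant $R'$-module.

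Now apply Theorem 2.1 to the ordinary group scheme $Q$. The graded-commutative algebra
$$\Theta=H^*(Q,R')$$
is finitely generated, hence noetherian, and the page $E_2(M)=H^*(Q,H^*(N,M))$ of (6) is a finitely generated $\Theta$-module.

From the second page onwards, the hypercohomology spectral sequence is functorial on $D^+(Q)$. Thus $\phi'$ maps the spectral sequence of $R'$ to $E_r(A)$. On the second page this map is the algebra homomorphism $\Theta\to E_2(A)$. Since $R'$ has zero differential, its spectral sequence has $d_r=0$ for all $r\ge2$. Therefore the image of $\Theta$ consists of permanent cycles.

It follows that $E_\infty(M)$ is a subquotient of $E_2(M)$ as a $\Theta$-module, so it is finitely generated over $\Theta$. Taking $M=A$ shows that $E_\infty(A)$ is a finitely generated algebra. In general, $E_\infty(M)$ is a finitely generated module over $E_\infty(A)$.

These are the associated graded objects of $H^*(G,A)$ and $H^*(G,M)$, for filtrations that are finite in each degree. Lifting homogeneous generators proves statement 2. ∎

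### Proof of Theorem A

By [EO2] (see also [CEO, Theorem 1.1]), there is an exact faithful symmetric tensor functor $\Phi:\mathcal C\to\mathrm{Ver}_p$. Put $\mathcal D=\mathcal C\boxtimes\mathrm{Ver}_p$, and extend $\Phi$ to the $\mathrm{Ver}_p$-linear symmetric tensor functor
$$\widetilde\Phi:\mathcal D\to\mathrm{Ver}_p,\qquad M\boxtimes Y\mapsto\Phi(M)\otimes Y.$$

Tannakian reconstruction (see [De, §8]) identifies $\mathcal D$ with the tensor category of all finite modules over a finite group scheme $G$ in $\mathrm{Ver}_p$. Explicitly, $\widetilde\Phi$ has a right adjoint $I$ because the categories are finite, and $I$ is $\mathrm{Ver}_p$-linear by rigidity. The comonad $\widetilde\Phi I$ is therefore tensoring with the finite commutative Hopf algebra $\mathcal O(G)=\widetilde\Phi I(\mathbf 1)$, and the Barr–Beck theorem gives the equivalence.

As an abelian category, $\mathcal D$ is a direct sum of $p-1$ copies of $\mathcal C$, one of which is $\mathcal C\boxtimes\mathbf 1$. Also, the injective objects of $\mathcal D$ remain injective among all $G$-modules, since they are summands of modules $Y\otimes\mathcal O(G)$. Hence
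$$\mathrm{Ext}^*_{\mathcal C}(M,M')\cong H^*(G,\Phi(M'\otimes M^*)),$$
compatibly with cup products by $\mathrm{Ext}^*_{\mathcal C}(\mathbf 1,\mathbf 1)\cong H^*(G,\mathbf 1)$.

Since $G$ is finite, $(G_0)^\circ_{\mathrm{red}}$ is trivial. Theorem B with $A=\mathbf 1$ completes the proof. ∎
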